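# Convex Lattice Fields Have One Equilibrium State per Slope

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study fields of vector-valued heights and spins on $\mathbb Z^d$ with a convex, coercive, finite-range interaction, hard constraints included. We prove that the surface tension is strictly convex and that each admissible slope carries exactly one translation-invariant minimizer of the free energy. No uniform convexity, symmetry or correlation inequality is assumed. This extends Sheffield's theorem on real-valued random surfaces to vector-valued fields and many-body interactions. For real-valued convex finite-range potentials, it also answers two questions of Lammers and Tassy. Using the recent proof of the Kannan–Lovász–Simonovits conjecture, we further show that the covariance of these states is bounded by a multiple of that of the Gaussian free field. Applications include random Lipschitz maps $\mathbb Z^d\to\mathbb R^m$, anharmonic crystals, and convex spin systems.

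## 1 Introduction

A basic question about a lattice model is whether several phases can coexist. For crystals and interfaces, one asks whether the slope determines the phase and whether the surface tension is strictly convex. In finite volume, a convex Hamiltonian makes the free energy displacement convex. Strictness can be lost in the thermodynamic limit, however, and the known ways to keep it require a lower bound on the Hessian or an order on configurations. A uniformly random Lipschitz map into $\mathbb R^m$, $m\ge2$, has neither. In this work we show that convexity suffices.

A configuration $\psi=(\varphi,s)$ assigns to each $x\in\mathbb Z^d$ a height $\varphi(x)\in\mathbb R^m$ and a spin $s(x)\in\mathbb R^k$, where $m+k\ge1$. Its *field* $\eta=D\psi$ is
$$\eta(x)=\big(\varphi(x+e_1)-\varphi(x),\dots,\varphi(x+e_d)-\varphi(x),\,s(x)\big)\in\mathbb R^{m\times d}\times\mathbb R^k .$$
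A constant field $b=(u,w)$ has *slope* $u\in\mathbb R^{m\times d}$. Fix $r\ge1$ and let $Q=\{0,\dots,r\}^d$.

**Definition 1.1 (Convex Interaction).** A *convex interaction* is a convex, lower semicontinuous function $V$ of the height differences and spins in $Q$, with values in $[0,\infty]$, such that

1. $V(\eta)\ge c|\eta(0)|-C$ for some $c>0$, and
2. the interior of $\operatorname{dom}V=\{V<\infty\}$ contains a constant field.

We denote by $U$ the open convex set of slopes of such constant fields.

A *state* is a translation-invariant law $\mu$ of a field with $\mu|\eta(0)|<\infty$. Its slope is that of its mean. With $h(\mu)$ the specific entropy, the free energy and the surface tension are
$$\mathcal F(\mu)=\mu(V)-h(\mu),\qquad \sigma(u)=\inf\{\mathcal F(\mu):\mu\text{ has slope }u\}.$$
An *equilibrium state* of slope $u$ is a state of that slope with $\mathcal F(\mu)=\sigma(u)<\infty$.

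**Theorem 1.2 (Uniqueness and Fluctuations, informal).** *For every convex interaction,*

*(a) $\sigma$ is strictly convex on $U$, and each $u\in U$ has exactly one equilibrium state;*

*(b) in this state, height fluctuations are at most of the order of those of the Gaussian free field, and the spins have finite susceptibility.*

The full statements are Theorems 3.1 and 3.2.

### 1.1 Contributions

**Uniqueness.** We couple two competing states by flows driven by one Brownian motion. Equality in displacement convexity then forces one state to be the other plus an *independent* displacement. The reference state has full support, so $V$ must be affine along entire rays in the direction of this displacement. Coercivity then forces the displacement to vanish.

**Fluctuations.** We show that a diverging covariance would produce a plane wave along which all constraints are invariant, which is again impossible. Only this part uses the KLS theorem.

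### 1.2 Related Literature

**Gradient Phases.** For uniformly convex potentials, Funaki and Spohn [FS] proved uniqueness by a contraction argument for the Langevin dynamics; see [DGI] for strict convexity. Sheffield [Sh] developed the thermodynamic formalism for heights in $\mathbb R^m$. His proofs of strict convexity and uniqueness use cluster swapping and are confined to $m=1$ and nearest-neighbor interactions. Lammers and Tassy [LT] proved strict convexity for scalar Lipschitz models that are stochastically monotone. In [LT, §1.4] they ask whether the Lipschitz condition can be dropped and monotonicity relaxed. Theorem 3.1 removes both for convex finite-range interactions of real-valued fields. Without convexity, uniqueness can fail [BK]. Mihailescu and Peled [MiP] recently proved uniqueness of the Gibbs measure for scalar spins in $[-1,1]$ with even convex pair interactions.

**Displacement Convexity.** Uniqueness through displacement convexity goes back to McCann [Mc]; it is used in infinite volume in [EHL, HL]. The closest work is that of Narayanan and Vu [NV]. They prove strict convexity, without uniqueness of states, for the hive model by comparing admissible finite perturbations along Brenier maps. Finite perturbations play a related role in Lemma 3.5. Our coupling follows Lehec [Le] and Eldan [El], and Lemma 3.6 is in the spirit of the stability estimates in [EM].

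**Fluctuation Bounds.** Brascamp, Lieb and Lebowitz [BLL] proved Gaussian bounds under uniform convexity and raised the question for more general potentials; see also the open problems in [MP]. The results of [MaP, Da, Se] cover classes of scalar nearest-neighbor potentials. We know of no earlier bound for general vector-valued or many-body convex interactions.

### 1.3 Structure

Section 2 collects notation and cited results. Section 3 states the main results and proves uniqueness. Section 4 proves the fluctuation bound, and Section 5 gives applications. Appendix A contains the thermodynamic lemmas.

## 2 Preliminaries

Let $\Omega$ be the space of fields with the product topology. Write $\theta_x$ for the shift and $V_x=V\circ\theta_x$. For a box $B$, let $E_B$ be the space of configurations on $B$ modulo constant heights, and let $\eta_B\in E_B$ be the restriction of $\eta$.

The *coordinates* $\xi_e$ of $\xi\in E_B$ are the scalar components of its spins and of its height differences along edges of $B$. They define the Euclidean norm $|\xi|$ and the norm $\|\xi\|_1$. Lebesgue measure on $E_B$ is obtained by fixing one height. We write
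$$\Lambda_n=\{0,\dots,n-1\}^d,\qquad N=n^d,\qquad H_n=\sum_{x+Q\subset\Lambda_n}V_x .$$
Differential entropy is denoted by $h$, and equals $-\infty$ for laws without a density. We use the following known facts; see [BGVV, BGL] for (F2) and (F3).

**(F1)** Entropy is subadditive and concave. It is upper semicontinuous under weak convergence with bounded first moments. A real random variable satisfies $h(\xi)\le\log(2e\,\mathbb E|\xi|)$.

**(F2)** Log-concavity is preserved by affine images and weak limits. The support of a log-concave law is convex and contains the mean. The first moment of a linear functional controls its higher moments. A half-space containing the mean has mass at least $1/e$.

**(F3)** Call a law $\nu$ *$\delta$-strongly log-concave* if its density is $e^{-\delta|\xi|^2}$ times a log-concave function. Then
$$\operatorname{Var}_\nu f\le\frac{\nu|\nabla f|^2}{2\delta},\qquad W_2^2(\cdot,\nu)\le\frac{\mathrm{KL}(\cdot\,\|\,\nu)}{\delta},$$
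and $|\langle a,\xi-\mathbb E\xi\rangle|>t$ has probability at most $2e^{-\delta t^2/|a|^2}$.

**(F4)** [DSS, Theorem 2.2 and Remark 2.3]. If $P$ has a density and a finite first moment, there is a log-concave density $p$ maximizing $\int\log p\,dP$. It satisfies $\int gp\le\int g\,dP$ for every convex $g$ with values in $(-\infty,\infty]$. Comparing $p$ with its normalized powers $p^\beta$ near $\beta=1$ also gives $h(p)=-\int\log p\,dP\ge h(P)$.

**(F5)** The KLS theorem [BKL, Theorem 1.1], after an affine change of variables. A log-concave law with covariance $\Sigma$ satisfies $\operatorname{Var}f\le C\,\mathbb E\langle\Sigma\nabla f,\nabla f\rangle$ for Lipschitz $f$, with $C$ universal.

**Definition 2.1 (Convergence on Average).** Random elements $X_n$ of $E_{\Lambda_n}$ *converge on average* to $\mu$ if, for an independent uniform site $z\in\Lambda_n$ and every box $B$, the restriction $(\theta_zX_n)_B$ converges in law to the marginal of $\mu$ on $B$. The same definition applies to tuples.

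**Lemma 2.2 (Averaged Limits).** *For every state, the limit $h(\mu)=\lim N^{-1}h(\eta_{\Lambda_n})$ exists. If $\mathbb E\|X_n\|_1\le CN$, then a subsequence of $(X_n)$ converges on average to a state $\mu$, and along it*
$$\limsup N^{-1}h(X_n)\le h(\mu),\qquad \liminf N^{-1}\mathbb EH_n(X_n)\ge\mu(V).$$
*The functional $\mathcal F$ is affine, bounded below, and lower semicontinuous along weakly convergent sequences of states with bounded first moments. If $\mathcal F(\mu)<\infty$, then all marginals of $\mu$ have densities, and its mean lies in the interior of $\operatorname{dom}V$.*

In particular, $\sigma$ is convex and infinite outside $U$.

For $n>r$, the *torus measure* $\pi^u_n$ is the law on $\{(u,0)+D\psi:\psi\text{ is }n\text{-periodic}\}$ with density $Z_n(u)^{-1}\exp(-\sum_{x\in\Lambda_n}V_x)$. Restriction identifies this space with $E_{\Lambda_n}$. The measure $\pi_n^u$ is log-concave and translation invariant, and it has slope $u$.

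## 3 Main Results

Throughout, $V$ is a convex interaction.

**Theorem 3.1 (Main Result).**

*(a) The surface tension is finite exactly on $U$, and it is strictly convex there.*

*(b) Each $u\in U$ has a unique equilibrium state $\mu_u$. It is an ergodic gradient Gibbs measure with log-concave marginals.*

*(c) For $u\in U$, we have $\pi_n^u\to\mu_u$ weakly and $-N^{-1}\log Z_n(u)\to\sigma(u)$.*

**Theorem 3.2 (Gaussian Bound).** *For $u\in U$, the covariance matrices of $(\eta(x))_{x\in\Lambda_n}$ under $\pi_n^u$ are bounded in operator norm, uniformly in $n$. Moreover, there is $C=C(V,u)$ such that every local $C^1$ function $f$ with bounded gradient satisfies*
$$\operatorname{Var}_{\mu_u}f\le C\sum_x\mu_u\big|\partial f/\partial\eta(x)\big|^2. \tag{3.1}$$

We prove Theorem 3.1 in Section 3.3, after constructing a reference state and a coupling.

### 3.1 The Reference State

Fix $u\in U$. For $\delta\in[0,1]$, the function $V+\delta|\eta(0)|^2$ is a convex interaction with the same set $U$. Let $\pi_n^{u,\delta}$ be its torus measure.

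**Lemma 3.3 (Torus Free Energy).** *We have $-N^{-1}\log Z_n(u)\to\sigma(u)<\infty$, and every limit point of $\pi_n^u$ is an equilibrium state. Each moment of $\eta(0)$ under $\pi_n^{u,\delta}$ is bounded uniformly in $n$ and $\delta$.*

The proof is in Appendix A. Let $\mu^\delta$ be a limit point of $\pi_n^{u,\delta}$. Choose $\delta_j\downarrow0$ such that $\mu^{\delta_j}$ converges weakly, and call the limit $\mu_*$.

**Lemma 3.4 (Regularization).** *The state $\mu_*$ is an equilibrium state of slope $u$ with log-concave marginals. The marginals of $\mu^{\delta_j}$ are $\delta_j$-strongly log-concave, and*
$$e_j:=\mathcal F(\mu^{\delta_j})-\sigma(u)=o(\delta_j).$$

*Proof.* The regularized torus Hamiltonian minus $\delta|\eta_B|^2$ is convex. The log-concavity claims therefore follow from Prékopa's theorem and passage to the limit.

Put $q(\mu)=\mu|\eta(0)|^2$. By Lemma 3.3, $\mu^\delta$ minimizes $\mathcal F+\delta q$ at slope $u$. Comparison with $\mu^0$ gives $\mathcal F(\mu^\delta)\le\sigma(u)+C\delta$, so $\mu_*$ is an equilibrium state by lower semicontinuity. Comparison with $\mu_*$ then gives
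$$0\le e_j\le\delta_j\big(q(\mu_*)-q(\mu^{\delta_j})\big).$$
The bracket tends to zero by the moment bounds. ∎

A field is *feasible* if each of its shifts lies in the closure of $\operatorname{dom}V$. It is *strictly feasible* if each shift lies in the interior. Let $K$ be the closure in $\Omega$ of the set of bounded feasible fields. This is a convex set of feasible fields.

**Lemma 3.5 (Full Support).** *Every state with $\mu(V)<\infty$ is supported in $K$, and $\operatorname{supp}\mu_*=K$.*

*Proof.* Let $\xi\in\operatorname{supp}\mu$, and let $A$ be the event that $\eta_B$ lies in a small closed ball around $\xi_B$. The field $\mathbb E[\eta\mid A]$ is feasible by convexity, and is bounded by $\mu|\eta(0)|/\mu(A)$. Its restriction to $B$ lies in the ball. Hence $\xi\in K$.

Let $b$ be the mean of $\mu_*$. It is strictly feasible by Lemma 2.2, and lies in $\operatorname{supp}\mu_*$ by (F2). Suppose that $\psi$ is finitely supported and that $b+D\psi$ is strictly feasible. On a large torus, adding $D\psi$ preserves Lebesgue measure and changes finitely many terms of the Hamiltonian. These terms are nonnegative, and they are bounded near $b+D\psi$. Thus, for a large box $B$ and continuous $f\ge0$ supported near $b_B$,
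$$\pi_n^{u,\delta}\big[f(\eta-D\psi)\big]\ge c'\,\pi_n^{u,\delta}[f],$$
where $c'>0$ is independent of $n$ and $\delta$. Passing to the limit shows that $b+D\psi\in\operatorname{supp}\mu_*$.

Now let $\xi=b+D\psi$ be any bounded feasible field, so that $|\psi(x)|\le C(1+|x|)$. For $t\in(0,1)$, set
$$\chi_R(x)=\min\Big\{1,\Big(2-\frac{\log(1+|x|)}{\log R}\Big)_+\Big\},\qquad \xi^{R,t}=b+D\big((1-t)\chi_R\psi\big).$$
On $x+Q$ we have, uniformly in $x$,
$$\xi^{R,t}=\alpha\xi+(1-\alpha)b+O(1/\log R),\qquad \alpha=(1-t)\chi_R(x)\le1-t .$$
So $\xi^{R,t}$ is strictly feasible for large $R$, and it lies in $\operatorname{supp}\mu_*$. Let $R\to\infty$ and then $t\to0$. ∎

Write $O_B$ for the interior of the convex set $\{\xi_B:\xi\in K\}$. The marginal of $\mu_*$ on $B$ is log-concave, so it is carried by $O_B$ and has a positive density there.

### 3.2 Equality in Displacement Convexity

The next lemma is a dimension-free form of strict displacement convexity.

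**Lemma 3.6 (Entropy Gain).** *Let $\nu,\nu'$ be laws of finite entropy on a Euclidean space, each compactly supported or strongly log-concave. There are a coupling $(X,X')$ and a filtration $(\mathcal G_t)$ such that, for all $\varepsilon>0$ and $G=\mathbb E[X'-X\mid\mathcal G_\varepsilon]$,*
$$h\Big(\frac{X+X'}2\Big)\ge\frac{h(X)+h(X')}2+\frac\varepsilon8\,\mathbb E|X'-X-G|^2. \tag{3.2}$$
*The mutual information $I(X;\mathcal G_\varepsilon)$ equals $I(X;\sqrt\varepsilon X+Z)$, where $Z$ is an independent standard Gaussian. The same holds for $X'$.*

*Proof.* Let $a(t,y)$ be the barycenter of the probability measure proportional to $e^{\langle y,\xi\rangle-t|\xi|^2/2}\nu(d\xi)$. It is Lipschitz in $y$, uniformly in $t$. Let $W$ be a Brownian motion with filtration $(\mathcal G_t)$, and solve
$$dY_t=a(t,Y_t)\,dt+dW_t,\qquad Y_0=0 .$$
By the standard description of stochastic localization [El, EAM], $X=\lim Y_t/t$ has law $\nu$, and $Y_t-tX$ is a Brownian motion independent of $X$. Moreover, the conditional law of $X$ given $\mathcal G_t$ is the above measure with $y=Y_t$. This gives the information identity and $a_t:=a(t,Y_t)=\mathbb E[X\mid\mathcal G_t]$. Define $Y',X',a'_t$ from $\nu'$ using the same $W$.

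For an adapted square-integrable drift $v$ and $\bar Y_t=W_t+\int_0^tv$, Girsanov's theorem gives
$$\mathrm{KL}(\bar Y_T\,\|\,W_T)\le\tfrac12\int_0^T\mathbb E|v_t|^2dt$$
(see [Le]). Equality holds for $Y$ and $Y'$, because their path densities depend only on the endpoint. Also,
$$\mathrm{KL}(\bar Y_T\,\|\,W_T)=-h(\bar Y_T)+\frac{\mathbb E|\bar Y_T|^2}{2T}+\text{const}.$$
Apply this to $Y$, $Y'$ and their midpoint. With $f_t=a_t'-a_t$, the parallelogram law yields
$$h\Big(\frac{Y_T+Y_T'}2\Big)-\frac{h(Y_T)+h(Y'_T)}2\ge\frac18\Big(\int_0^T\mathbb E|f_t|^2dt-\frac1T\mathbb E\Big|\int_0^Tf_t\,dt\Big|^2\Big).$$
The martingale $f_t$ converges in $L^2$ to $X'-X$, so $\rho(t)=\mathbb E|X'-X-f_t|^2$ decreases to zero. By orthogonality of increments, the bracket equals $\int_0^T(1-2t/T)\rho(t)\,dt$. Pairing $t$ with $T-t$ bounds this from below, for $T>2\varepsilon$, by
$$\varepsilon\,(1-2\varepsilon/T)\big(\rho(\varepsilon)-\rho(T-\varepsilon)\big).$$
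Finally, divide the three endpoints by $T$, which leaves the entropy difference unchanged, and let $T\to\infty$. Use $h(Y_T/T)\ge h(X)$, the same bound for $X'$, and (F1) for the midpoint. ∎

We say that random elements $X_n'\in E_{\Lambda_n}$ *approximate* an equilibrium state $\mu'$ if their coordinates are uniformly integrable, they converge on average to $\mu'$, and
$$\mathbb EH_n(X_n')-h(X_n')\le N\mathcal F(\mu')+o(N).$$
The restrictions of $\mu'$ to $\Lambda_n$ are an example. Lemma 2.2 shows that any such sequence satisfies $h(X_n')\ge Nh(\mu')-o(N)$. For laws on $E_{\Lambda_n}$, define
$$d_n(X,X')=\inf_{\text{couplings}}N^{-1}\sum_e\mathbb E\min\{1,|X_e-X'_e|\}.$$

**Proposition 3.7 (Rigidity).** *Let $\mu'$ be an equilibrium state of slope $u'$, and suppose that $2\sigma(\frac{u+u'}2)=\sigma(u)+\sigma(u')$. Then there is a stationary field $F$, independent of $\eta\sim\mu_*$, such that $\eta+F\sim\mu'$ and*
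$$\sigma(u')\ge\sigma(u)+c\,\mathbb E|F(0)|. \tag{3.3}$$
*If $u'=u$, then $\mu'=\mu_*$, and every sequence $(X_n')$ approximating $\mu'$ satisfies*
$$\lim_{j\to\infty}\limsup_{n\to\infty}d_n\big(X_n',\mu^{\delta_j}_{\Lambda_n}\big)=0. \tag{3.4}$$

*Proof.* Let $(X'_n)$ approximate $\mu'$. We may assume that each $X_n'$ is bounded. Indeed, condition it on a ball so large that its law changes by at most $1/n$ in total variation, and its energy and entropy change by at most $1$. By Lemma 3.4, we can choose $\varepsilon_j>0$ with
$$e_j/\varepsilon_j\to0,\qquad \varepsilon_j/\delta_j\to0 .$$

*Step 1: estimates in a box.* Fix $j$. Couple $X\sim\mu^{\delta_j}_{\Lambda_n}$ and $X'=X_n'$ by Lemma 3.6 with $\varepsilon=\varepsilon_j$. Put
$$\Delta(\xi,\xi')=\tfrac12V(\xi)+\tfrac12V(\xi')-V\big(\tfrac12(\xi+\xi')\big)\ge0 .$$
By uniform integrability, every averaged limit of the midpoints $X''=(X+X')/2$ has slope $(u+u')/2$. Lemma 2.2 therefore gives
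$$\mathbb EH_n(X'')-h(X'')\ge N\sigma\big(\tfrac{u+u'}2\big)-o(N).$$
Combining this with (3.2) and the hypothesis on $\sigma$, we obtain, as $n\to\infty$,
$$\sum_{x+Q\subset\Lambda_n}\mathbb E\Delta(\theta_xX,\theta_xX')+\frac{\varepsilon_j}8\mathbb E|X'-X-G|^2\le\frac{e_j}2N+o(N). \tag{3.5}$$

The Gaussian bound on entropy gives $I(X;\mathcal G_{\varepsilon_j})\le\frac12\varepsilon_j\mathbb E|X|^2\le C\varepsilon_jN$. Couple the conditional law of $X$ given $\mathcal G_{\varepsilon_j}$ optimally to its unconditional law. By (F3), this produces a copy $\hat X$ of $X$, independent of $\mathcal G_{\varepsilon_j}$, with
$$\mathbb E|X-\hat X|^2\le CN\varepsilon_j/\delta_j. \tag{3.6}$$

To bound the information about $X'$, add independent noise to all its coordinates. The noise orthogonal to $E_{\Lambda_n}$ is irrelevant, so subadditivity gives
$$I(X';\mathcal G_\varepsilon)\le\sum_e\big[h(\sqrt\varepsilon X'_e+Z_e)-h(Z_e)\big]\le N\omega(\varepsilon).$$
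Here $\omega(\varepsilon)\to0$ as $\varepsilon\to0$ by (F1), since the $X_e'$ have bounded first moments. Consequently,
$$h(X'-G)\ge h(X'\mid\mathcal G_{\varepsilon_j})\ge N\big(h(\mu')-\omega(\varepsilon_j)\big)-o(N). \tag{3.7}$$

*Step 2: the limit.* Take any $n=n_j$ so large that the $o(N)$ terms are at most $N\varepsilon_j/j$. By (3.5) and (3.6), the vectors $X-\hat X$ and $X'-X-G$ have mean squared norm $o(N)$ as $j\to\infty$. Also $\mathbb E\|G\|_1\le CN$. Hence, along a subsequence, $(X,\hat X,G,X')$ converges on average to a stationary tuple $(\eta,\eta,F,\eta+F)$ with $\eta\sim\mu_*$ and $\eta+F\sim\mu'$.

The fields $\eta$ and $F$ are independent. Indeed, $\hat X$ is independent of $G$, and its local law does not depend on the site.

Since $X'-G$ converges on average to $\mu_*$, (3.7) and Lemma 2.2 give
$$h(\mu')\le h(\mu_*). \tag{3.8}$$
Both $\eta$ and $\eta+F$ are almost surely strictly feasible, and $\Delta$ is continuous at such pairs. Thus (3.5) and Fatou's lemma give $\Delta(\eta,\eta+F)=0$ almost surely.

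*Step 3: rays.* By independence and Lemma 3.5, almost every value $f$ of $F$ has the following property: for $\mu_*$-almost every $\eta$,
$$\eta+f\in K\qquad\text{and}\qquad\Delta(\eta,\eta+f)=0 .$$
Such $\eta$ are dense in $K$. Hence $K+f\subset K$, and so $O_Q+f_Q\subset O_Q$. Since $V$ is continuous on $O_Q$, we also get $\Delta(\xi,\xi+f_Q)=0$ for every $\xi\in O_Q$.

For $\xi\in O_Q$, the ray $\{\xi+tf_Q:t\ge0\}$ therefore stays in $O_Q$, and $V$ is affine on each interval of length one in $t$. So $V$ is affine on the whole ray, and by coercivity its slope is at least $c|f(0)|$. It follows that
$$V(\eta+F)\ge V(\eta)+c|F(0)|\quad\text{almost surely.}$$
Taking expectations and using (3.8) proves (3.3).

If $u'=u$, then (3.3) forces $F=0$, so $\mu'=\mu_*$. In this case $X'-\hat X$ converges on average to zero. The argument applies along any subsequence of $j$ and for all sufficiently large $n_j$, which proves (3.4). ∎

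### 3.3 Proof of Main Theorem

*Proof of Theorem 3.1.* (a) The finiteness claim follows from Lemmas 2.2 and 3.3. Suppose that $u,u'\in U$ satisfy $2\sigma(\frac{u+u'}2)=\sigma(u)+\sigma(u')$. Both slopes have equilibrium states. Since $\mathbb EF(0)$ has slope $u'-u$, (3.3) gives
$$\sigma(u')\ge\sigma(u)+c|u'-u| .$$
Exchanging $u$ and $u'$ and adding the two inequalities shows that $u=u'$.

(b) By Proposition 3.7, every equilibrium state of slope $u$ equals $\mu_*$. Suppose $\mu_*=t\mu_1+(1-t)\mu_2$, with $0<t<1$ and states $\mu_1,\mu_2$. Affinity of $\mathcal F$ and part (a) show that both $\mu_i$ are equilibrium states of slope $u$. Thus $\mu_*$ is ergodic. The Gibbs property is Lemma A.1.

(c) This follows from Lemma 3.3 and uniqueness. ∎

## 4 Gaussian Bounds on Fluctuations

We first convert the energy into a constraint. Add a real spin $\zeta(x)$ at each site, and consider the interaction equal to $\zeta(0)$ if $\zeta(0)\ge V$ and to $+\infty$ otherwise. This is a convex interaction with the same set $U$. Integrating out $\zeta$ returns $\pi_n^u$, so it suffices to bound the covariance of this *lifted* model. In this section, $\eta$, $\pi_n$, $\mu=\mu_u$, $K$ and $O_B$ refer to the lifted model.

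A *site variable* $\omega$ is one scalar component of $\varphi(x)$, $s(x)$ or $\zeta(x)$. We measure heights relative to a neighboring site. Under $\mu$, and under $\pi_n$ for large $n$, the conditional law of $\omega$ given the other site variables is as follows.

- A component of $\varphi(x)$ or $s(x)$ is uniform on its feasible interval $[l,l']$, which is bounded by coercivity. Put $R_\omega=(\omega-l)/(l'-l)$.
- The variable $\zeta(x)$ has feasible interval $[l,\infty)$ with $l=V_x$, and $R_\omega=\omega-l$ is standard exponential.

In both cases $R_\omega$ is independent of the other variables, and it depends only on a box $B$ around $x$. Let $\mathcal W\subset E_B$ be the interior of the convex set defined by the constraints involving $\omega$. Let $p$ be the projection that forgets $\omega$. On $p(\mathcal W)$, the function $l$ is convex and $l'$ is concave. Hence $R_\omega$ is locally Lipschitz on $\mathcal W$, and its gradient is continuous at almost every point.

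**Lemma 4.1 (Soft Modes).** *Suppose that the covariances $\Sigma_n$ of $\pi_n$ are unbounded. Then there is a nonzero bounded field $f$ such that, for every site variable $\omega$, the function $R_\omega$ is constant on segments in $O_B$ parallel to $f_B$.*

*Proof.* Pass to a subsequence along which $\lambda_n=\|\Sigma_n\|\to\infty$. Since $\Sigma_n$ commutes with shifts, it has a top eigenvector
$$F_n(x)=e^{i\kappa_n\cdot x}v_n,\qquad |v_n|=1 .$$
Its real and imaginary parts are fields, since it lies in the range of $\Sigma_n$. Along a further subsequence, $F_n$ converges to a nonzero plane wave $F$, whose real and imaginary parts are also fields.

Fix $\omega$. Let $g\in C^1(\mathbb R)$ have compactly supported derivative and satisfy $\mathbb Eg(R_\omega)=0$. Let $q\in C_c^1(p(\mathcal W))$. Then $A=g(R_\omega)\,(q\circ p)$ is a bounded Lipschitz local function. Define
$$\mathbf A=N^{-1/2}\sum_{x\in\Lambda_n}e^{-i\kappa_n\cdot x}A\circ\theta_x,\qquad L=N^{-1/2}\sum_{x\in\Lambda_n}F_n(x)\cdot\eta(x),\qquad a=\pi_n[\nabla\mathbf A].$$
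Covariances and dot products below are bilinear, and variances are taken with absolute values.

*Step 1: a covariance identity.* The function $A\circ\theta_x$ has conditional mean zero given all site variables except one. That variable enters $L$ with coefficient $O(N^{-1/2})$. Hence $\operatorname{Cov}(\mathbf A,L)=O(1)$.

On the other hand, $\operatorname{Var}L=\lambda_n$, and translation invariance gives $\operatorname{Cov}(a\cdot\eta,L)=\lambda_n\pi_n[\partial_{F_n}A]$. By Cauchy–Schwarz,
$$\big|\pi_n[\partial_{F_n}A]\big|\le O(\lambda_n^{-1})+\big(\lambda_n^{-1}\operatorname{Var}(\mathbf A-a\cdot\eta)\big)^{1/2}. \tag{4.1}$$

*Step 2: the remainder.* Let $P$ be the spectral projection of $\Sigma_n$ onto eigenvalues above $\sqrt{\lambda_n}$. Since $\operatorname{tr}\Sigma_n\le CN$, its rank is $o(N)$. As $|\nabla\mathbf A|\le C$, (F5) gives
$$\operatorname{Var}(\mathbf A-a\cdot\eta)\le C\sqrt{\lambda_n}+C\lambda_n\,\pi_n|P(\nabla\mathbf A-a)|^2 .$$
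We claim that the last expectation tends to zero.

Given $\beta>0$, choose a bounded Lipschitz map $\Gamma$ with $\mu|\nabla A-\Gamma|^2<\beta$. Form $T$ from $\nabla\mathbf A$ by replacing $\nabla A$ with $\Gamma$ and dropping the $o(N)$ terms with $x+B\not\subset\Lambda_n$. The gradient $\nabla A$ is bounded and $\mu$-almost everywhere continuous, and $\pi_n\to\mu$. Therefore
$$\limsup_n\pi_n|\nabla\mathbf A-T|^2\le C\beta .$$

The map $T$ is $C_\Gamma N^{-1/2}$-Lipschitz on $E_{\Lambda_n}$. For an optimal coupling of $X\sim\pi_n$ and $\hat X\sim\mu^{\delta_j}_{\Lambda_n}$, we have
$$\mathbb E|T(X)-T(\hat X)|^2\le C_\Gamma\,d_n(X,\hat X).$$
Applying the Poincaré inequality in (F3) to each direction in the range of $P$ gives
$$\mathbb E\big|P\big(T(\hat X)-\mathbb ET(\hat X)\big)\big|^2\le C_\Gamma\frac{\operatorname{rank}P}{\delta_jN}\longrightarrow0 .$$
By Lemma 3.3 and Theorem 3.1, the torus measures approximate $\mu$, so (3.4) applies. Letting $n\to\infty$, then $j\to\infty$, then $\beta\to0$ proves the claim.

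*Step 3: conclusion.* Passing to the limit in (4.1) gives $\mu[\partial_FA]=0$. The term in which the derivative falls on $q\circ p$ has mean zero, so
$$\mu\big[g'(R_\omega)\,(q\circ p)\,\partial_FR_\omega\big]=0 .$$
Here $g'$ is an arbitrary function in $C_c(\mathbb R)$, $q$ is arbitrary, and $(R_\omega,p)$ determines the point of $\mathcal W$. Hence $\partial_FR_\omega=0$ almost surely, and so Lebesgue-almost everywhere in $O_B$. As $R_\omega$ is locally Lipschitz, we may take for $f$ whichever of $\operatorname{Re}F$ and $\operatorname{Im}F$ is nonzero. ∎

*Proof of Theorem 3.2.* Suppose that the covariances are unbounded. Let $f$ be as in Lemma 4.1, and let $b$ be the mean of $\mu$. Let $m(\tau)$ be the infimum over $x$ of the distance from $(\theta_x(b+\tau f))_Q$ to the complement of the domain of the lifted interaction. Since $f$ is bounded, $m$ is continuous. By convexity, $I=\{m>0\}$ is an open interval, and it contains $0$.

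For $\tau\in I$, all small finitely supported perturbations of $b+\tau f$ are bounded and feasible. Thus $(b+\tau f)_B\in O_B$ for every box $B$. Let $e_\omega$ be the field obtained by increasing $\omega$ by one. By Lemma 4.1,
$$R_\omega(b+\tau f+te_\omega)$$
does not depend on $\tau$ in a compact subinterval of $I$, provided $|t|$ is small. This quantity is affine in $t$, and its value and slope determine the distances from $\omega$ to the ends of its feasible interval. These distances are therefore constant for $\tau\in I$.

At $\tau=0$, all these distances exceed some $\rho>0$. So $b+\tau f\pm\rho e_\omega$ is feasible for every $\omega$ and every $\tau\in I$. The vectors $\pm\rho e_\omega$, restricted to a translate of $Q$, have a fixed ball in their convex hull. Hence $m$ is bounded below on $I$ by a positive constant, and $I=\mathbb R$.

The whole line $b+\tau f$ is thus feasible. Since $\zeta\ge0$ on feasible fields, the $\zeta$-component of $f$ vanishes. Coercivity of $V$ then forces its other components to vanish, a contradiction.

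Finally, (F5) and the covariance bound give (3.1) for the torus measures, with a uniform constant. The inequality passes to $\mu_u$ by weak convergence and the moment bounds. ∎

## 5 Applications

**Corollary 5.1 (Height Fluctuations).** *For every convex interaction, $u\in U$ and $x\ne0$,*
$$\mu_u|\varphi(x)-\varphi(0)-ux|^2\le\begin{cases}C\log(1+|x|),&d=2,\\ C,&d\ge3.\end{cases}$$

*Proof.* For a finitely supported unit flow $a$ from $0$ to $x$, we have $\varphi(x)-\varphi(0)=\sum_ea_e\nabla_e\varphi$, the sum running over edges. Apply (3.1) to each component and minimize $\sum_ea_e^2$. The infimum is the effective resistance between $0$ and $x$. ∎

### 5.1 Random Lipschitz Maps

Take $k=0$. Let $V=0$ if $|\varphi(e_i)-\varphi(0)|\le1$ for all $i$, and $V=\infty$ otherwise. Then $U=\{u:|ue_i|<1\text{ for all }i\}$. For every $m$, each of these slopes has a unique state of maximal entropy, and this state is localized when $d\ge3$. The same conclusions hold after adding many-body constraints such as $|\Delta\varphi|\le1$.

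### 5.2 Anharmonic Crystals

Consider the energy $\sum_{x\sim y}W(|\varphi(x)-\varphi(y)|)$ for heights in $\mathbb R^m$. Let $W$ be positive, convex, increasing and unbounded, with $W(2t)\le CW(t)$. For these potentials, Sheffield's variational principle [Sh, Chapter 6] states that every ergodic gradient Gibbs measure of finite specific free energy minimizes the free energy at its slope. Theorem 3.1 therefore gives exactly one such Gibbs measure for each slope. For hard constraints, our uniqueness statement concerns equilibrium states only: we do not exclude Gibbs measures that fail to minimize the free energy.

Periodic interactions are covered as well. In each period cell, treat one height as $\varphi$, and treat the other heights, measured relative to it, as spins. This is a volume-preserving linear change of variables. Provided the resulting interaction satisfies Definition 1.1, both theorems apply.

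### 5.3 Convex Spin Systems

For $m=0$ there is no slope. Every convex interaction then has a unique equilibrium state, and (3.1) gives $\operatorname{Var}\sum_{x\in\Lambda}s_i(x)\le C|\Lambda|$ for each spin component. Thus these systems show neither coexistence of equilibrium states nor divergent susceptibility, at any positive temperature.

## A Auxiliary Results

*Proof of Lemma 2.2.* The first moment bound gives tightness, and averaged limits are stationary and integrable. The energy bound follows because $V$ is nonnegative and lower semicontinuous.

For the entropy bound, fix $\ell\ge2$. Tile $\Lambda_n$ by translates of $\Lambda_\ell$, leaving $O(\ell n^{d-1})$ sites. Choose edges joining the tiles and the remaining sites into a tree. The restrictions to the tiles, the height differences along these edges, and the remaining spins form a volume-preserving system of coordinates.

There are $J\le CN\ell^{-d}+o(N)$ coordinates of the last two kinds. By (F1) and Jensen's inequality, their entropy is at most $J\log(CN/J)$. Average over the offsets of the tiling, and use concavity and upper semicontinuity. This gives
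$$\limsup N^{-1}h(X_n)\le\ell^{-d}h(\eta_{\Lambda_\ell})+C\ell^{-d}\log\ell, \tag{A.1}$$
where $C$ depends only on the first moment bound and the dimensions. Taking $X_n=\eta_{\Lambda_n}$ proves that $h(\mu)$ exists. The entropy bound, the lower semicontinuity of $\mathcal F$, and the existence of densities also follow from (A.1).

Using a spanning tree of $\Lambda_n$ in the same way gives
$$h(X_n)\le CN\log\big(2+\mathbb E\|X_n\|_1/N\big). \tag{A.2}$$
With coercivity, this bounds $\mathcal F$ from below. Affinity holds because the entropy of a mixture of two laws exceeds the corresponding average by at most $\log2$. Finally, a law with a density on a convex set has its mean in the interior. ∎

*Proof of Lemma 3.3.* Adding small i.i.d. uniform noise to the configuration of a strictly feasible constant field shows that $\sigma(u)<\infty$. Let $\mu$ have slope $u$, mean $b$, and finite free energy. We first prove that
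$$\log Z_n(u)\ge-N\mathcal F(\mu)-o(N). \tag{A.3}$$

Apply (F4) to $\eta_{\Lambda_n}$, and let $Y$ have the resulting density. Then $\mathbb EY=b$ and
$$\mathbb EH_n(Y)-h(Y)\le N\mathcal F(\mu)+o(N).$$
The coordinates of $Y$ have bounded first moments, so $\mathbb E|Y-b|^2\le CN$ by (F2).

Let $X$ have density
$$\tilde Z^{-1}\exp\big(-H_n(\xi)-n^{-1/2}|\xi-b|^2+\langle y,\xi-b\rangle\big),$$
with $y$ chosen so that $\mathbb EX=b$. This is possible because $b$ is interior to the support. The Gibbs variational inequality, tested with $Y$, gives $\log\tilde Z\ge-N\mathcal F(\mu)-o(N)$.

Write $X=b+D\psi$, with the height of $\psi$ at the origin equal to zero. Each component of $\psi(x)$ is a sum of at most $dn$ centered coordinates. By (F3) and a union bound, $\|\psi\|_\infty\le n^{7/8}$ with probability tending to one. By (F2), $\langle y,X-b\rangle\le0$ with probability at least $1/e$. Hence, for large $n$,
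$$\int_{\|\psi\|_\infty\le n^{7/8}}e^{-H_n(b+D\psi)}\,d\psi\ge\tilde Z/4. \tag{A.4}$$

Fix $t\in(0,1)$, and set
$$\chi(x)=\min\{1,\ n^{-15/16}\operatorname{dist}(x,\mathbb Z^d\setminus\Lambda_n)\},\qquad\psi'=(1-t)\chi\psi .$$
Extend $\psi'$ periodically. The map $\psi\mapsto\psi'$ has Jacobian at least $(1-t)^{(m+k)N}e^{-o(N)}$. On $x+Q\subset\Lambda_n$, with $\alpha=(1-t)\chi(x)$, we have
$$b+D\psi'=\alpha(b+D\psi)+(1-\alpha)b+O(n^{-1/16}).$$
As $1-\alpha\ge t$ and $V$ is continuous at $b$, convexity gives, for large $n$,
$$V_x(b+D\psi')\le V_x(b+D\psi)+(1-\alpha)(V(b)+1).$$
On the $o(N)$ translates of $Q$ that wrap around the torus, $\psi'=O(n^{-1/16})$, so those terms are at most $V(b)+1$. The torus energy of $b+D\psi'$ is thus at most $H_n(b+D\psi)+CtN+o(N)$. Changing variables in (A.4) and letting $t\to0$ proves (A.3).

The torus energy minus the entropy of $\pi_n^u$ equals $-\log Z_n(u)$. So (A.2), (A.3) and coercivity bound $\pi^u_n|\eta(0)|$. The bound is uniform in $\delta\in[0,1]$, since the regularized partition function decreases in $\delta$. By (F2), all moments are bounded.

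Every limit point of $\pi_n^u$ therefore has slope $u$. By Lemma 2.2, its free energy is at most $\liminf(-N^{-1}\log Z_n(u))$ along the corresponding subsequence. By (A.3), the upper limit is at most $\sigma(u)$. Both remaining claims follow. ∎

**Lemma A.1 (Gibbs Property).** *For finite $\Lambda$, let $H^\Lambda$ be the sum of the $V_x$ for which $x+Q$ meets $\Lambda$. Under $\mu_u$, the conditional law of the configuration in $\Lambda$, given the configuration outside, has density proportional to $e^{-H^\Lambda}$.*

*Proof.* Let $B$ contain all these sets $x+Q$. Let $\mathcal W\subset E_B$ be the open set on which each term of $H^\Lambda$ has its argument in the interior of $\operatorname{dom}V$. For $f,g\in C_c(\mathcal W)$, consider
$$\mathbb E\Big[f(\eta)\int g(\eta+D\psi)\,e^{-H^\Lambda(\eta+D\psi)}\,d\psi\Big],$$
where $\psi$ ranges over configurations supported in $\Lambda$. Under $\pi_n^u$ with $n$ large, this expression is symmetric in $f$ and $g$. The integrand is bounded and continuous, so the symmetry holds under $\mu_u$. It extends to nonnegative measurable functions on $\mathcal W$.

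Almost surely $\eta_B\in\mathcal W$. For such $\eta$, the set of $\psi$ with $(\eta+D\psi)_B\in\mathcal W$ agrees, up to a null set, with the set where $H^\Lambda(\eta+D\psi)$ is finite. Taking $g=1_{\mathcal W}$ gives the claimed conditional law. ∎
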